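\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newcommand\QQ{\mathbb Q}\newcommand\ZZ{\mathbb Z}\newcommand\RR{\mathbb R}
\newcommand\CC{\mathbb C}\newcommand\GG{\mathbb G}\newcommand\PP{\mathbb P}
\newcommand\EE{\mathbb E}\newcommand\VV{\mathbb V}\newcommand\bA{\mathbb A}
\newcommand\Qb{\overline{\QQ}}
\newcommand\fg{\mathfrak g}\newcommand\fh{\mathfrak h}\newcommand\fm{\mathfrak m}
\newcommand\cO{\mathcal O}\newcommand\cA{\mathcal A}\newcommand\cZ{\mathcal Z}
\newcommand\cF{\mathcal F}\newcommand\cD{\mathcal D}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\CH}{CH}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
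\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}

\title{Atypical loci of bounded height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Zilber--Pink conjecture in bounded height for every de Rham $p$-adic local system, pure or mixed, on a variety of any dimension over a number field. Isolated points are included, and their degrees are not restricted. In two situations we also bound the height. This gives a structure theorem for the curves with a given Newton polygon and torsion $K_2$-symbol, and a specialization theorem for algebraic cycles on abelian schemes over bases of any dimension.
\end{abstract}
\maketitle

\section{Introduction}

A family of algebraic varieties over a number field gives rise to a variation of mixed Hodge structure (VMHS) and to a $p$-adic local system. An unexpected cycle on a fiber, or an unexpected relation among given cycles, is seen by both: the Mumford--Tate group of the first drops, and so does the Galois group of the second. A subvariety of the base is \emph{atypical} if the drop along it is too large for its codimension. The Zilber--Pink conjecture \cite{Kl,BKU,BU} predicts that there are finitely many maximal atypical subvarieties.

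In positive dimension much of this follows from functional transcendence. The isolated points are the arithmetic part of the problem. For Shimura varieties they are studied through isogeny estimates, which have no known analogue for nonclassical variations. Acu\~na, Akman and Kerr \cite{AAK} found another route for normal functions coming from $K_2$ of curves. At a torsion point the real regulator vanishes, and they show that it has finitely many zeros. This mechanism depends on the weights. A normal function of weight $-1$, for instance, has no real regulator at all.

In this article we replace the real regulator by a $p$-adic function which exists in all weights. It lives on an infinite cover of the base and vanishes at the lifts of an atypical point and of its conjugates. The product formula then shows that the atypical points of bounded height are not Zariski dense.

\subsection{Statement of results}

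Let $S$ be a smooth, geometrically connected, quasi-projective variety of dimension $d\ge1$ over a number field $K\subset\Qb\subset\CC$. Let $h$ be the Weil height attached to a projective embedding. Fix a place $v\mid p$ of $K$ and a $\QQ_p$-local system $\EE$ on $S$ which is de Rham at $v$. By \cite{LZ} this can be checked on one fiber, and it holds whenever $\EE$ is of geometric origin.

For an irreducible subvariety $Y\subseteq S_{\Qb}$, let $\fg_Y$ be the Lie algebra of the Zariski closure of the arithmetic monodromy of $\EE$ on a resolution of $Y$, over any number field of definition. Put $\fg=\fg_S$. For a point $s$, the algebra $\fg_s$ comes from the Galois action on $\EE_s$. An embedding $\sigma\colon\Qb\to\Qb_p$ above $v$ attaches to the local system $\fg/\fg_Y$ its Hodge--Tate graded pieces $\Gr^i_\sigma(\fg/\fg_Y)$, numbered so that $\QQ_p(1)$ has degree $-1$. We call $Y$ \emph{atypical} if
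\begin{equation}\label{atyp}
\codim_S Y<\sum_{i<0}\rk\Gr^i_\sigma(\fg/\fg_Y)\qquad\text{for every $\sigma$ above $v$.}
\end{equation}
With Mumford--Tate groups in place of Galois groups, the right side is the codimension of the Mumford--Tate subdomain of $Y$, and \eqref{atyp} is the definition used in \cite[\S1.3]{AAK}.

\begin{thm}\label{T1}
Let $B$ be a real number.
\begin{itemize}
\item[(a)] The points $s\in S(\Qb)$ with $h(s)\le B$ which lie on an atypical subvariety are not Zariski dense.
\item[(b)] Only finitely many maximal atypical subvarieties have a Zariski dense set of points of height at most $B$. In particular, only finitely many isolated atypical points have height at most $B$.
\end{itemize}
\end{thm}

This follows from a transversality statement for the Higgs field $\theta\colon T_S\to\Gr^{-1}(\fg)$, which is the graded of the connection on $D_{\rm dR}(\EE)$.

\begin{thm}\label{T2}
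For every $B$ there is a dense open set $S_B\subseteq S$ with the following property. If $s\in S_B(\Qb)$ and $h(s)\le B$, then for some $\sigma$ above $v$ the map
\begin{equation}\label{surj}
\theta\colon T_{\sigma s}S\longrightarrow\bigoplus_{i\ne0}\Gr^i_\sigma(\fg/\fg_s)
\end{equation}
is surjective. In particular $\fg/\fg_s$ has only the degrees $0$ and $-1$, the latter with multiplicity at most $d$.
\end{thm}

So the Galois group drops only as it does at the torsion points of a semiabelian variety of dimension at most $d$. The Kummer sheaves of such varieties show that this is sharp.

\begin{cor}\label{C3}
Let $\VV$ be a de Rham local system on $S$ with absolutely irreducible geometric monodromy. Assume that $\rk\Gr^{-1}\VV>d$, or that $\VV$ has a degree other than $0$ and $-1$. Let $R_1,\dots,R_r\in H^1(S,\VV)$ be classes of de Rham extensions which are linearly independent in $H^1(S_{\Qb},\VV)$. Then the points $s$ of height at most $B$ at which the $R_j(s)\in H^1(K(s),\VV_s)$ are dependent are not Zariski dense.
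\end{cor}

The regulators of classical and higher Chow cycles are de Rham \cite{NN}, so the corollary covers normal functions of every weight.

In the next two theorems there is no hypothesis on heights. The first concerns the geometric setting of \cite{AAK}. Let $\Delta$ be a two-dimensional lattice polygon. For an irreducible Laurent polynomial $F(x_1,x_2)$ with Newton polygon $\Delta$, let $C^*$ be the normalization of $\{F=0\}\subset\GG_m^2$. The \emph{unit rank} of $F$ is the rank of $\cO(C^*)^\times$ modulo constants; it is at least $2$. Call $F$ an \emph{$A$-factor} if it has algebraic coefficients and $\{x_1,x_2\}$ is torsion in $K_2(\Qb(C^*))$. By \cite{GM} these are the factors of $A$-polynomials of $3$-manifolds with torus boundary.

Let $\mathcal L_\Delta$ be the variety of polynomials with Newton polygon $\Delta$, up to scalars, together with an ordering of the roots of each edge polynomial. These roots define a map $t\colon\mathcal L_\Delta\to\GG_m^n$, where $n$ is the lattice perimeter. The unit rank is always less than $n$.

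\begin{thm}\label{T4}
The $A$-factors in $\mathcal L_\Delta$ of unit rank at most $r$ lie on finitely many locally closed subvarieties $Y$ of dimension at most $r$, consisting of irreducible polynomials, such that
\begin{itemize}
\item[(i)] $t$ is an \'etale map from $Y$ to a torsion coset of $\GG_m^n$;
\item[(ii)] for $y\in Y(\CC)$, the regulator of $\{x_1,x_2\}$ in $H^1(C_y^*,\CC/\QQ(2))$ vanishes if and only if $t(y)$ is torsion.
\end{itemize}
Up to translation in $\GG_m^2$, there are only finitely many $A$-factors with Newton polygon $\Delta$ and unit rank $2$.
\end{thm}

Infinite families do occur. For each root of unity $\zeta\ne1$, the polynomial $x_2(1-x_1)-(1-\zeta x_1)$ is an $A$-factor of unit rank $3$.

For the second theorem, let $\cA\to S$ be a polarized abelian scheme of relative dimension $g$, with generically finite moduli map and Zariski dense monodromy in $\mathrm{Sp}_{2g}$. Let $a\ge0$ with $2a+1\le g$, and let $\mathbf V$ be the primitive part of $H_{2a+1}(\cA/S)(-a)$.

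\begin{thm}\label{T5}
Suppose that $2d<\rk\mathbf V$. Let $Z_1,\dots,Z_r$ be families of homologically trivial $a$-cycles on $\cA/S$ whose normal functions have $\QQ$-linearly independent $\mathbf V$-components. Then there is a dense open set $S^\circ\subseteq S$ such that $Z_{1,s},\dots,Z_{r,s}$ are linearly independent in $\CH_a(\cA_s)\otimes\QQ$ for every $s\in S^\circ(\Qb)$.
\end{thm}

For $a=1$ the inequality on $d$ holds automatically. Examples with $r$ arbitrarily large are given by Nori's cycles on abelian threefolds \cite{No}.

\begin{rem}
Theorem \ref{T1} falls short of the full conjecture in two ways. We do not bound the height of atypical points in general. Also, the theorem concerns Galois groups. It applies unconditionally to loci defined by algebraic cycles and by relations among them. To pass to arbitrary Hodge loci one would need the Mumford--Tate conjecture and the algebraicity of the isolated points.
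\end{rem}

\subsection{Outline of the paper}

In \S\ref{S2} we study the Sen operator of a fiber, that is, its Hodge--Tate degree operator. It does not vary continuously with the point, but it stays in a continuously varying affine space of dimension at most $d$. It also lies in $\fg_s$. If \eqref{surj} is not surjective, this incidence is a nontrivial equation on an infinite cover of $S$. Although $\fg_s$ varies, the equations stay in one finite-dimensional space.

In \S\ref{S3} we show that points of bounded height cannot be dense if many of their conjugates nearly satisfy such an equation. The essential feature is that the estimate is uniform over all finite covers. Theorems \ref{T1} and \ref{T2} follow in \S\ref{S4}. The two applications, with their height bounds, occupy \S\S\ref{S5}--\ref{S6}.

\subsection{Relation to other works}

For atypical subvarieties of positive dimension see \cite{BKU,BU}, and for torsion loci of normal functions see \cite{KT,GZ}. Galois-special subvarieties were introduced by Kreutz \cite{Kr}. Cadoret and Tamagawa \cite{CT} treat points of bounded \emph{degree} on curves, when the geometric monodromy Lie algebra is perfect.

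Apart from \cite{AAK}, the results we know on isolated points of unbounded degree concern classical variations. For abelian varieties, non-density in bounded height is due to Habegger and Pila \cite{HP}, and the height restriction is removed in \cite{OA1}. Curves in $\cA_2$ and $Y(1)^3$ are settled in \cite{OA2,Pa}. According to \cite{SA}, Alp\"oge has announced a proof for all mixed Shimura varieties.

The families of \cite{AAK} consist of the smooth curves in a single fiber of $t$. Theorem \ref{T4} treats all fibers at once, singular curves included, and so addresses the finiteness question of \cite{GM} for $A$-factors. The case $a=0$ of Theorem \ref{T5} belongs to the circle of Silverman's specialization theorem and the relative Manin--Mumford conjecture; see \cite{GH,BCGT}. Our height bound in \S\ref{S6} follows the strategy used by Gao and Zhang \cite{GZ} for Ceresa and Gross--Schoen cycles.

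Several ideas in the main proof are borrowed. Lemma \ref{sen} is a form of geometric Sen theory, compare \cite{LZ,He,RC}. Approximating Hodge--Tate periods at finite level goes back to Scholze \cite{Sc2}. Lemma \ref{aux} is an arithmetic relative of Josefson's theorem on pluripolar sets \cite{Jo}. The use of $p$-adic Hodge theory on torsion points is due to Coleman \cite{Co}; see \cite{DP} for a recent development.

\section{Sen operators in families}\label{S2}

Theorem \ref{T2} is unaffected by shrinking $S$, and it suffices to prove it on a finite \'etale cover, for one place above $v$. So in \S\S\ref{S2}--\ref{S4.1} we assume that the monodromy group $\Gamma$ of $\EE$ has connected Zariski closure $G$. We also assume that there is a finite \'etale map $(z_1,\dots,z_d)\colon S\to\bA^d\setminus\{q=0\}$. Write $k=K_v$, and identify $\fg$ with the Lie algebra of $G$.

\subsection{The comparison isomorphism}

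We use the following results of Liu and Zhu \cite[Thms.~1.5, 3.9]{LZ}. On the connected rigid variety $S_k^{\rm an}$, a local system $W$ with one de Rham fiber has a filtered bundle with connection $D_{\rm dR}(W)$. There is an isomorphism
\begin{equation}\label{comp}
W\otimes\cO\mathbb B_{\rm dR}\cong D_{\rm dR}(W)\otimes\cO\mathbb B_{\rm dR}
\end{equation}
respecting filtrations and connections. All this is compatible with tensor products and pullback.

Hence $W\mapsto\Gr(W):=\Gr D_{\rm dR}(W)$ is an exact tensor functor from representations of $G$ to graded vector bundles. On it act the degree operator $w$ and the operators $\theta_j=\Gr\nabla_{\partial/\partial z_j}$. They are derivations for the tensor product and satisfy
\[
[\theta_i,\theta_j]=0,\qquad[\theta_j,w]=\theta_j.
\]
Writing $\theta_\tau=\sum\tau_j\theta_j$, we get
\begin{equation}\label{conj}
e^{\theta_\tau}\,w\,e^{-\theta_\tau}=w+\theta_\tau.
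\end{equation}
For $x\in S(\bar k)$, a tensor isomorphism $W\otimes\CC_p\cong\Gr(W)_x\otimes\CC_p$ turns $(w,\theta_1,\dots,\theta_d)$ into an element of $\fg^{d+1}\otimes\CC_p$. The elements so obtained form one $G(\CC_p)$-orbit, which we call $\Omega_x$.

Let $\widetilde S=\varprojlim S_m$ be the $\Gamma$-torsor of $\EE$, with each $S_m$ connected and finite \'etale over $S$. For an integer $\nu>0$ put
\[
U=\{|z_j|\le p^\nu,\ |q|\ge p^{-\nu}\}\subset S_k^{\rm an},\qquad T_j=1+p^{\nu+1}z_j.
\]
Let $X_m$ be obtained from $S_m\otimes_\QQ\QQ(\mu_{p^m})$ by adjoining $p^m$-th roots of $T_1,\dots,T_d$. It is smooth, finite flat over $S$, and \'etale over $U$. Let $U_m$ be the preimage of $U$ in $X_m$, and put $\widetilde U=\varprojlim U_m$. Let $\mathcal R$ be the completion of $\bigcup\cO(U_m)$ for the supremum norm. The group $\Gamma$ acts on $\widetilde U$ through $\widetilde S$.

\begin{lem}\label{sen}
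There is $\psi=(\psi_0,\dots,\psi_d)\in\fg^{d+1}\otimes\mathcal R$ with the following properties at each $y\in\widetilde U(\bar k)$, with image $x\in U$.
\begin{itemize}
\item[(i)] We have $\psi(y)\in\Omega_x$, and $\psi(\gamma y)=\Ad(\gamma)\psi(y)$ for $\gamma\in\Gamma$.
\item[(ii)] For some $\tau\in\CC_p^d$, the Hodge--Tate isomorphism of the fiber at $x$, trivialized by $y$, takes $w$ to $\psi_0(y)+\sum\tau_j\psi_j(y)$ and takes $\theta_j$ to $\psi_j(y)$.
\end{itemize}
\end{lem}

\begin{proof}
The $T_j$ make $U$ finite \'etale over a rational subdomain of the unit torus. So $\widetilde U$ is affinoid perfectoid with $\widehat\cO(\widetilde U)=\mathcal R$ \cite[\S4]{Sc1}. By \cite[Cor.~6.15]{Sc1},
\[
\Gr\cO\mathbb B_{\rm dR}(\widetilde U)=\mathcal R[\mathsf t^{\pm1},V_1,\dots,V_d],\qquad V_j=\frac{T_j-[T_j^\flat]}{p^{\nu+1}\mathsf t},
\]
where $\mathsf t$ is the cyclotomic period. Here $\nabla V_j=\mathsf t^{-1}dz_j$, and $\Gamma$ fixes $\mathsf t$ and the $V_j$. The degree $0$ part of \eqref{comp} is therefore a $\Gamma$-equivariant tensor isomorphism
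\[
\alpha(V)\colon W\otimes\mathcal R[V]\longrightarrow\Gr(W)\otimes\mathcal R[V]
\]
with $(\partial/\partial V_j+\theta_j)\alpha=0$. Thus $\alpha(V)=e^{-\theta_V}\alpha(0)$. Put $\psi=\alpha(0)^{-1}(w,\theta_1,\dots,\theta_d)\alpha(0)$; this satisfies (i).

Pullback to $y$ sends $V_j$ to some $\tau_j\in\CC_p$, and sends \eqref{comp} to the comparison isomorphism of the fiber. So the Hodge--Tate isomorphism at $x$ is $\alpha(\tau)(y)$, and (ii) follows from \eqref{conj}.
\end{proof}

\subsection{The equations}

Let $\fh\subseteq\fg$ be a Lie subalgebra. Define $\cZ_\fh\subseteq\fg^{d+1}\otimes\CC_p$ to be the set of $(\xi_0,\dots,\xi_d)$ for which there is a $\tau$ such that
\begin{itemize}
\item $\xi:=\xi_0+\sum\tau_j\xi_j$ lies in $\fh\otimes\CC_p$, and
\item the kernel of $\ad\xi$ on $(\fg/\fh)\otimes\CC_p$ and the vectors $\xi_1,\dots,\xi_d$ do not span $(\fg/\fh)\otimes\CC_p$.
\end{itemize}

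\begin{lem}\label{eqs}
There is a finite-dimensional $\QQ_p$-space $\mathscr P$ of polynomials on $\fg^{d+1}$ such that:
\begin{itemize}
\item[(i)] a nonzero $P\in\mathscr P$ vanishes identically on $\Omega_x$ only for $x$ in a nowhere dense analytic subset of $S_k^{\rm an}$;
\item[(ii)] for every $\fh$, some nonzero $P_\fh\in\mathscr P$ vanishes on $\Omega_x\cap\cZ_\fh$ for all $x$.
\end{itemize}
\end{lem}

\begin{proof}
We first show that $\cZ_\fh\cap\Omega_x$ is never Zariski dense in $\Omega_x$. Work over $\CC_p$ and denote a point of $\Omega_x$ by $(w,\theta_1,\dots,\theta_d)$. Let $\Phi\subseteq G$ be the constructible set of $\gamma$ such that $\Ad(\gamma)(w,\theta_1,\dots,\theta_d)$ satisfies the two conditions with $\tau=0$. By \eqref{conj}, it suffices to show that
\[
\Phi\times\bA^d\longrightarrow G,\qquad(\gamma,\tau)\longmapsto\gamma e^{-\theta_\tau}
\]
is not dominant. If it were, its differential on some smooth stratum would be surjective somewhere, hence by equivariance at a point $(\gamma,0)$. Identify $T_\gamma G$ with $\fg$ by right translation and put $\xi=\Ad(\gamma)w$. A vector $\xi'$ tangent to $\Phi$ satisfies $[\xi',\xi]\in\fh$, and the factor $\bA^d$ contributes the span of the $\Ad(\gamma)\theta_j$. By the second condition these do not span $\fg/\fh$, a contradiction.

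For a polynomial $P$ over $\QQ_p$, let $W_P$ be the representation of $G$ which it generates. Evaluation at $(w,\theta_1,\dots,\theta_d)$ is a section of $\Gr(W_P)^\vee$. This section vanishes at $x$ exactly when $P|_{\Omega_x}=0$. Call $P$ \emph{trivial} if the section is zero. Since $S_k^{\rm an}$ is smooth and connected, a nontrivial $P$ has the property in (i). Since each $\Omega_x$ is irreducible, a product of nontrivial polynomials is nontrivial.

The sets $\cZ_\fh$ form a constructible family over $\QQ_p$ as $\fh$ varies. So there is an integer $c$ such that each is a Boolean combination of the zero sets of at most $c$ polynomials over $\QQ_p$ of degree at most $c$. Let $P_\fh$ be the product of the nontrivial ones among them. On the part of $\bigcup_x\Omega_x$ where $P_\fh\ne0$, membership in $\cZ_\fh$ holds everywhere or nowhere. That part is dense in some $\Omega_x$, so membership holds nowhere.

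Take for $\mathscr P$ a complement to the trivial polynomials among those of degree at most $c^2$, and project each $P_\fh$ to it.
\end{proof}

\section{An auxiliary function}\label{S3}

We normalize $|p|=p^{-1}$ and $\ord_p p=1$. In the next lemma, $\epsilon$ does not depend on $X$.

\begin{lem}\label{aux}
Given $p$, $d$, $B\ge0$ and $\lambda>0$, there is $\epsilon>0$ with the following property. Let $X$ be a smooth connected variety of dimension $d$ over $\QQ$, and $u\colon X\to\bA^d$ a finite map of degree $\delta$. Let $f$ be an analytic function with $|f|\le1$ on the affinoid $\{|u|\le1\}\subset X_{\QQ_p}^{\rm an}$. Let $\kappa\ge1$ be an integer such that, counting with multiplicity,
\begin{equation}\label{avg}
\sum_{u(y)=0}\ord_p f(y)\le\epsilon\kappa\delta.
\end{equation}
Consider the points $y\in X(\Qb)$ with $h(u(y))\le B$ such that
\begin{equation}\label{small}
|u(\sigma y)|\le p^{-1}\quad\text{and}\quad|f(\sigma y)|\le p^{-\kappa}
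\end{equation}
for a fraction at least $\lambda$ of the embeddings $\sigma\colon\QQ(y)\to\Qb_p$. These points are not Zariski dense in $X$.
\end{lem}

\begin{proof}
Choose an integer $b$ with $\lambda b\log p>\log p+dB$, and put $\epsilon=1/(3b^{d+1})$.

Let $\Lambda=\ZZ_p\langle u_1,\dots,u_d\rangle$ and $\fm=(p,u_1,\dots,u_d)$. The ring $\mathcal B$ of power-bounded functions on $\{|u|\le1\}$ is a finite torsion-free $\Lambda$-module of rank $\delta$. By \eqref{avg} the norm $\Nm f\in\Lambda$ is nonzero. The Hilbert--Samuel function of $\mathcal B/f\mathcal B$ has the form
\[
\operatorname{length}\bigl(\mathcal B/(f\mathcal B+\fm^M\mathcal B)\bigr)=\mu\,M^d/d!+O(M^{d-1}).
\]
At a prime of height one in the regular local ring $\Lambda_\fm$, the length of $\mathcal B/f\mathcal B$ is the order of $\Nm f$. The associativity formula for multiplicities thus gives
\[
\mu=\ord_\fm(\Nm f)\le\ord_p\bigl((\Nm f)(0)\bigr)\le\epsilon\kappa\delta.
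\]
Let $D$ be a large multiple of $\kappa$. Put $M=bD$ and $J=\fm^M\mathcal B+f^{M/\kappa}\mathcal B$. Filtering by powers of $f$, we find
\[
\operatorname{length}(\mathcal B/J)\le\frac M\kappa\cdot2\epsilon\kappa\delta M^d<\delta D^{d+1}.
\]
So $\mathcal B/J$ has fewer than $p^{\delta D^{d+1}}$ elements.

Choose $\ell_1,\dots,\ell_\delta\in\cO(X)$ integral over $\ZZ[u]$ and linearly independent over $\QQ[u]$. By the pigeonhole principle, $J$ contains a nonzero function
\[
A=\sum_{j=1}^\delta\ \sum_{0\le i_1,\dots,i_d<D}c_{i,j}\,u^i\ell_j,\qquad c_{i,j}\in\ZZ,\quad|c_{i,j}|_\infty<p^D.
\]
Let $y$ be one of the points under consideration. Where \eqref{small} holds we have $|A(\sigma y)|\le p^{-M}$. At all other places we estimate $A$ term by term. If $A(y)\ne0$, the product formula gives
\[
\lambda bD\log p\le D\log p+dDB+O(\log D),
\]
with an implied constant independent of $y$. This fails for large $D$. So all the points lie on $\{A=0\}$.
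\end{proof}

\section{Points of bounded height}\label{S4}

\subsection{Proof of Theorem \ref{T2}}\label{S4.1}

Let $\Sigma$ be the set of $s$ with $h(s)\le B$ for which \eqref{surj} fails to be surjective for every $\sigma$ above $v$. Suppose that $\Sigma$ is Zariski dense.

\emph{A limiting equation.} For $s\in\Sigma$ choose a lift $\tilde s\in\widetilde S(\Qb)$. It identifies $\fg_s$ with a subalgebra $\fh$ of $\fg$. The conjugates of $\tilde s$ over $K$ give the same $\fh$, because $\widetilde S$ and its $\Gamma$-action are defined over $K$. Let $P_s$ be the polynomial $P_\fh$ of Lemma \ref{eqs}, scaled to lie in the unit sphere of $\mathscr P$ for a fixed basis. The sphere is compact and $S$ is irreducible. So the sphere contains a point $P$ such that, for each neighborhood of $P$, the $s\in\Sigma$ with $P_s$ in that neighborhood are Zariski dense.

\emph{Coordinates.} Regard $S$ as a variety over $\QQ$, and choose a finite map $u\colon S\to\bA^d_\QQ$. Put $\lambda=[k:\QQ_p]/(2[K:\QQ])$. The heights $h(u(s))$ are bounded on $\Sigma$. After multiplying $u$ by a power of $p$, we may therefore assume the following for each $s\in\Sigma$: a fraction at least $\lambda$ of the $p$-adic embeddings $\sigma$ of $K(s)$ lie above $v$ and satisfy $|u(\sigma s)|\le p^{-1}$.

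This property survives a translation of $u$ by an element of $p\ZZ^d$. No nowhere dense analytic subset of $\bA^d$ contains $p\ZZ^d$. So by Lemma \ref{eqs}(i) we may also assume that $P|_{\Omega_x}\ne0$ for all $x\in S(\bar k)$ with $u(x)=0$.

Let $\epsilon$ be given by Lemma \ref{aux} for $\lambda$ and a bound for $h(u(s))$ on $\Sigma$. Choose $\nu$ so that $U$ contains $\{|u|\le1\}\subset S_k^{\rm an}$, and take $\psi$ from Lemma \ref{sen}.

Let $s\in\Sigma$, and let $\tilde y$ be any point of $\varprojlim X_m$ above $\tilde s$. If $\sigma$ lies above $v$ and $\sigma s\in U$, then
\begin{equation}\label{van}
P_s(\psi(\sigma\tilde y))=0.
\end{equation}
Indeed, the Hodge--Tate degree operator at $\sigma s$ lies in $\fh\otimes\CC_p$, since it preserves every Galois-stable subspace of every tensor construction. Lemma \ref{sen}(ii) and the failure of surjectivity in \eqref{surj} then say that $\psi(\sigma\tilde y)\in\cZ_\fh$.

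\emph{Descent to finite level.} Put $\varphi=P(\psi)\in\mathcal R$. Multiplying $P$ and all $P_s$ by one power of $p$, we may assume $|\varphi|\le1$. Let $\mathcal X\subset\widetilde U(\bar k)$ be the profinite set where $u=0$. Give it the probability measure which is the limit of the uniform measures, with multiplicities, at finite level.

On each $\Gamma$-orbit in $\mathcal X$, the function $\varphi$ is the restriction of a nonzero regular function on $G_{\CC_p}$, by Lemma \ref{sen}(i). Every nonempty open subset of the $p$-adic Lie group $\Gamma$ is Zariski dense in $G$. So the zero set of $\varphi$ in $\mathcal X$ has measure zero. By dominated convergence there is an integer $\kappa\ge1$ with
\[
1+\int_{\mathcal X}\min(\ord_p\varphi,\kappa)\le\epsilon\kappa.
\]
Choose $m$ and $f_0\in\cO(U_m)$ with $|f_0-\varphi|\le p^{-\kappa}$. For any $\beta\in\CC_p$ we have
\[
\int_{\ZZ_p}\ord_p(\beta+cp^\kappa)\,dc\le\min(\ord_p\beta,\kappa)+1.
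\]
So for some $c\in\ZZ_p$, the function $f=f_0+cp^\kappa$ satisfies $\int_{\mathcal X}\ord_pf\le\epsilon\kappa$.

Put $f=1$ on the part of $X_m\otimes_\QQ\QQ_p$ lying above the other $p$-adic places of $K$. Then \eqref{avg} holds for $X_m$, and hence for one of its connected components $X$. Since $S_m$ is connected, $X$ surjects onto $S_m$. So each $\tilde s$ has a lift $\tilde y$ whose image $y\in X_m$ lies in $X$.

If $P_s$ is close enough to $P$, then $|P_s(\psi)-f|\le p^{-\kappa}$ on $\widetilde U$. By \eqref{van}, the point $y$ then satisfies \eqref{small} for a fraction at least $\lambda$ of its embeddings. By Lemma \ref{aux} these $y$ are not dense in $X$. So the corresponding $s$ are not dense in $S$, contrary to the choice of $P$.\qed

\subsection{Proof of Theorem \ref{T1}}

For (a), let $s\in S_B(\Qb)$ have height at most $B$, let $\sigma$ be as in Theorem \ref{T2}, and let $Y$ be a subvariety through $s$. Choose a resolution $Y'\to Y$ on which the tangent bundle of the smooth locus of $Y$ extends to a subbundle $\mathcal T$ of the pullback of $T_S$. The Higgs field of $\EE|_{Y'}$ takes values in $\Gr_\sigma(\fg_Y)$. So $\theta\colon T_S\to\Gr_\sigma(\fg/\fg_Y)$ kills $\mathcal T$ generically, and hence everywhere on $Y'$.

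At a point above $s$ we have $\fg_s\subseteq\fg_Y$. There $\theta$ therefore surjects onto the part of $\Gr_\sigma(\fg/\fg_Y)$ of nonzero degree. That part has rank at most $d-\dim Y$, so $Y$ is not atypical.

For (b), suppose there are infinitely many such subvarieties $Y$. The Zariski closure of their union has an irreducible component $Z$ in which those $Y$ with $Y\subsetneq Z$ have dense union. By maximality $Z$ is not atypical, so for some $\sigma$
\[
\sum_{i<0}\rk\Gr^i_\sigma(\fg/\fg_Z)\le\codim_SZ.
\]
The left side depends only on the place $v'$ which $\sigma$ induces on a field of definition of $Z$ containing $K$. Apply (a) to the smooth locus of $Z$ and the place $v'$. We obtain one of the $Y$ and an embedding $\sigma'$ above $v'$ with
\[
\sum_{i<0}\rk\Gr^i_{\sigma'}(\fg_Z/\fg_Y)\le\codim_ZY.
\]
The sum of the two inequalities contradicts the atypicality of $Y$.\qed

\subsection{Proof of Corollary \ref{C3}}\label{S4.3}

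Let $\EE$ be the extension of $\QQ_p^r$ by $\VV$ defined by the $R_j$, and let $V$ be a fiber of $\VV$. Let $N$ and $N_0$ be the Zariski closures of the geometric monodromy groups of $\EE$ and $\VV$. By absolute irreducibility, $N_0$ is reductive, and the kernel of $N\to N_0$ is $\mathrm{Hom}(\QQ_p^r/L,V)$ for some subspace $L$. The extension of $L$ by $V$ is a representation of $N_0$, so it splits geometrically. By independence, $L=0$.

A relation among the $R_j(s)$ gives a Galois-invariant vector $e\in\EE_s$ outside $\VV_s$. The map $\xi\mapsto\xi e$ is then an equivariant surjection $\fg/\fg_s\to\VV_s$. Theorem \ref{T2} rules this out for $s\in S_B$ of height at most $B$.\qed

\section{Application to Laurent polynomials}\label{S5}

The tame symbols of $\{x_1,x_2\}$ at the punctures of $C^*$ are, up to sign, nonzero powers of the edge roots, and every edge root occurs. So $t$ is torsion at an $A$-factor. We scale $F=\sum a_mx^m$ so that one fixed vertex coefficient is $1$. For an $A$-factor, the boundary coefficients are then algebraic integers with bounded conjugates.

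\begin{lem}\label{htA}
The $A$-factors in $\mathcal L_\Delta$ have bounded height.
\end{lem}

\begin{proof}
Let $\ord\colon\Qb^\times\to\QQ$ be a valuation, and suppose that $\ord a_m<0$ for some $m$. Then an interior monomial dominates on some region of the complement of the tropical curve of $F$. That region is bounded, so one of its edges lies on a rational line which misses the origin. Choose a point of this edge with $\QQ$-linearly independent coordinates. By \cite{BG} it equals $(\ord x_1,\ord x_2)$ for a real valuation of $\Qb(C^*)$. But $\{f_1,f_2\}\mapsto\ord f_1\wedge\ord f_2\in\bigwedge^2_\QQ\RR$ respects the Steinberg relation, so $\{x_1,x_2\}$ is not torsion. Hence all the $a_m$ are algebraic integers.

Conjugates of $A$-factors are $A$-factors, so it remains to bound the complex absolute values $|a_m|$. We use a computation going back to Deninger \cite{De}. Put
\[
\omega=\frac{dx_1}{x_1}\wedge\frac{dx_2}{x_2},\qquad
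\eta=\log|x_1|\,d\arg x_2-\log|x_2|\,d\arg x_1,
\]
and $\varrho=\log|F|\operatorname{Re}\omega+d\arg F\wedge\eta$. Off the curve we have $d\varrho=\operatorname{Re}(d\log F\wedge\omega)=0$. The integral of $\varrho$ over a tube around a loop $\gamma$ in the smooth part of the curve is $\pm2\pi\int_\gamma\eta$. This is zero, because $\eta$ is exact for an $A$-factor.

Two tori $\{|x_1|,|x_2|\text{ constant}\}$ which miss the curve are homologous in $\GG_m^2$, so in the complement of the curve they differ by such tubes. Thus $\varrho$ has the same integral over both. If the term $a_mx^m$ exceeds the sum of the absolute values of the others on such a torus, the integral is $-4\pi^2$ times the mean of $\log|F/x^m|$. Letting the normalized vertex dominate, we see that this mean is always $0$.

Now suppose that $H=\log\max|a_m|\to\infty$ along a sequence of $A$-factors. Pass to a subsequence on which each $H^{-1}\log|a_m|$ converges in $[-\infty,1]$. Let $m$ be a vertex of the convex hull of the exponents with limit $1$. For a suitable small $(c_1,c_2)\in\RR^2$, we have $F=a_mx^m(1+o(1))$ on the torus $|x_i|=e^{c_iH}$. So $\log|a_m|=o(1)$, a contradiction.
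\end{proof}

\begin{prop}\label{famA}
Let $Y\subseteq\mathcal L_\Delta$ be an irreducible subvariety in which the $A$-factors of unit rank at most $r$ are dense. Then $\dim Y\le r$, and a dense open subset of $Y$ satisfies \textup{(i)} and \textup{(ii)} of Theorem \ref{T4}.
\end{prop}

\begin{proof}
We may assume that $d:=\dim Y>0$. After shrinking $Y$ and passing to a finite \'etale cover, $Y$ is smooth and the $C^*_y$ are the complements of disjoint sections in a smooth projective family of connected curves $C_y$. The regulator of $\{x_1,x_2\}$ gives an extension
\[
0\to\mathbf V\to\mathbf E\to\QQ(0)\to0,\qquad V_y=H^1(C_y^*,\QQ(2)),
\]
of admissible VMHS, and likewise of $p$-adic local systems. Since $\cF^0V_y=0$, there is a unique lift $e(y)\in\cF^0E_y$ of $1$. The regulator at $y$ vanishes exactly when $e(y)$ is rational.

At an $A$-factor $s$ the extension splits in the category of mixed realizations \cite{Hu}. So $e(s)$ is rational and is fixed by an open subgroup of the Galois group. In particular the $p$-adic system has a de Rham fiber. By Lemma \ref{htA}, we can choose an $A$-factor $s$ of unit rank at most $r$ at which the conclusion of Theorem \ref{T2} holds.

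Let $N$ be the connected algebraic monodromy group of $\mathbf E$, and put $W=\mathrm{Lie}(N)\,e(s)\subseteq V_s$. This is a sub-MHS, because $N$ is normal in the generic Mumford--Tate group \cite{An}. The space $\fg\,e(s)$ contains $W\otimes\QQ_p$ and is a quotient of $\fg/\fg_s$. The degrees of $V_s$ are $-1$ and $-2$. So $\fg\,e(s)$ is purely of degree $-1$, and
\[
\dim W\le d.
\]
A nonzero Hodge substructure of $H^1(C_s)(2)$ comes from an isogeny factor of the Jacobian, so its $p$-adic realization has a part of degree $-2$. Hence $W\cap H^1(C_s)(2)=0$. Thus $W$ has type $(-1,-1)$, and by Abel's theorem it is spanned by classes of units on $C_s^*$. This gives $\dim W\le r$.

The period map takes values in a single monodromy orbit \cite{An,GK}. So in a flat trivialization on the universal cover of $Y$, the vector $e(y)$ lies in the orbit $O=N e(s)$, which has dimension $\dim W$. On $E_s/H^1(C_s)(2)$ the group $N$ acts by translations. The image of $O$ there is a rational affine space $O'$, also of dimension $\dim W$. The equivariant map $O\to O'$ is finite \'etale, hence an isomorphism over $\QQ$. The coordinates of $e(y)$ in $O'$ are the logarithms of the tame symbols.

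As in \cite[\S5]{AAK}, the derivative of $e(y)$ along a tangent vector $\partial$ is, up to a constant, the class of the logarithmic form $\mathrm{Res}\bigl((\partial F/F)\,\omega\bigr)$. This form vanishes only if $F$ divides $\partial F$, and with our normalization that forces $\partial F=0$. So $y\mapsto e(y)$ is generically an immersion.

It follows that $\dim W=d$, and that $\log t$ is generically a local isomorphism onto a $d$-dimensional affine space which is rational after division by $2\pi i$. This proves (i) and the bound $d\le r$. Finally, $e(y)$ is rational if and only if its image in $O'$ is rational, that is, if and only if $t(y)$ is torsion. This proves (ii).
\end{proof}

The first assertion of Theorem \ref{T4} follows by Noetherian induction. For the second, observe that the set of $A$-factors of unit rank $2$ is stable under translation by torsion points. Its Zariski closure is therefore stable under $\GG_m^2$, and it has dimension at most $2$. All orbits have dimension $2$, so there are finitely many.

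\section{Application to abelian schemes}\label{S6}

We turn to Theorem \ref{T5}. The projector onto $\mathbf V$ is induced by a relative correspondence \cite{Ku}. Applying it, we may assume that the normal functions of the $Z_i$ take values in $\mathbf V$. Shrinking $S$, we may assume that the components of the $Z_i$ are flat and that the moduli map is quasi-finite.

Since $\mathbf V$ has no fixed part, the classes of the normal functions in $H^1(S(\CC),\mathbf V)$ are independent. So Corollary \ref{C3} applies to their $p$-adic realizations. It remains to bound the height of those $s$, in some dense open set, at which the $Z_{i,s}$ are dependent.

We use the adelic line bundles of Yuan and Zhang \cite{YZ}. Let $\overline{\mathcal P}$ be the Poincar\'e bundle of the polarization on $\cA\times_S\cA$, with its canonical integrable adelic structure \cite[\S6.1]{YZ}. Let $\overline M_{ij}$ be the Deligne pairing of $2a+1$ copies of $\overline{\mathcal P}$ along $Z_i\times_SZ_j\to S$ \cite[\S4.1]{YZ}. Its height function is the arithmetic intersection number
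\[
h_{ij}(s)=\overline{\mathcal P}^{\,2a+1}\cdot(Z_{i,s}\times Z_{j,s}).
\]
For $n\in\RR^r$ put $h_n=\sum n_in_jh_{ij}$.

\begin{lem}\label{zero}
If $n\in\QQ^r$ and $\sum n_iZ_{i,s}=0$ in $\CH_a(\cA_s)\otimes\QQ$, then $h_n(s)=0$.
\end{lem}

\begin{proof}
Let $Y\subset\cA_s\times\PP^1$ be irreducible of dimension $a+1$ and dominant over $\PP^1$. Let $W\subset\cA_s$ be irreducible of dimension $a$. Let $\overline L$ be the Deligne pairing of $2a+1$ copies of $\overline{\mathcal P}$ along $Y\times W\to\PP^1$. It suffices to show that the height function of $\overline L$ is constant.

Composing $W\to\cA_s$ with multiplication by $m$ replaces $\overline L$ by $m^{2a+1}\overline L$. On the other hand, $\overline{\mathcal P}$ is a difference of nef adelic line bundles, and $[m]_*W$ is numerically equivalent to $m^{2a}W$. So $m^{2a+1}\overline L$ is a difference of nef adelic line bundles on $\PP^1$ of degree $O(m^{2a})$. At every place, the curvature measure of $\overline L$ therefore has total variation $O(1/m)$ for all $m$, and so vanishes. Hence $\overline L$ is the trivial bundle with constant metrics.
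\end{proof}

Let $\mathbf E$ be the extension of $\QQ(0)^r$ by $\mathbf V$ given by the normal functions. For $n\in\RR^r$, let $\beta_n(s)$ be the unique real vector in $\cF^0E_s$ lifting $n$. In a flat trivialization this is the Betti map of $\sum n_iZ_i$.

\begin{lem}\label{betti}
If $n\ne0$, then $\beta_n$ is an immersion at some point.
\end{lem}

\begin{proof}
We use the Ax--Schanuel theorem for VMHS \cite{GK,Ch}, in the following form. Let $\mathcal Y\subset S\times\cD$ be an irreducible analytic germ in the graph of the period map. Let $Y$ be the Zariski closure of its projection to $S$, and $\cD_Y$ the orbit of the connected monodromy group of $Y$. Then $\dim\mathcal Y^{\rm Zar}\ge\dim\mathcal Y+\dim\cD_Y$.

As in \S\ref{S4.3}, the monodromy group of $\mathbf E\oplus H_1(\cA/S)$ is $N=\mathrm{Sp}_{2g}\ltimes V^r$. The fiber of $\beta_n$ over a vector $e$ is the complex analytic set where $e\in\cF^0$. If $\beta_n$ is nowhere immersive, some fiber has positive dimension at a Hodge generic point. Let $\mathcal Y$ be the graph over an irreducible germ of it.

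The monodromy group of $Y$ is normal in $N$ \cite{An}, and it has infinite image in $\mathrm{Sp}_{2g}$. So it equals $N$. The condition $e\in\cF^0$ is algebraic, and it has codimension $\frac12\rk\mathbf V$ in the $N$-orbit. Ax--Schanuel now gives $d-\frac12\rk\mathbf V\ge\dim\mathcal Y$, contrary to hypothesis.
\end{proof}

\begin{lem}\label{ineq}
There are $c_1,c_2>0$ and a dense open subset of $S$ on which $h_n\ge c_1h-c_2$ for all unit vectors $n\in\RR^r$.
\end{lem}

\begin{proof}
In flat real coordinates on $\cA\times_S\cA$, the curvature of $\overline{\mathcal P}$ is the constant $2$-form pairing the two factors by the polarization. Its $(2a+1)$-st power pairs the $(2a+1)$-forms on the two factors. By Stokes' theorem, integrating the constant $(2a+1)$-forms along $Z_i/S$ gives the differential of the Betti map of $Z_i$. So $\sum n_in_j\overline M_{ij}$ has curvature
\[
\omega_n=c_0\,Q(d\beta_n,d\beta_n),
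\]
where $Q$ polarizes $\mathbf V$ and $c_0\ne0$ is a constant.

By Griffiths transversality, $d\beta_n$ takes values in $V^{-1,0}\oplus V^{0,-1}$, and its first component is complex linear. After changing the sign of $\overline{\mathcal P}$ if necessary, $\omega_n$ is thus semipositive, with the same kernel as $d\beta_n$. Lemma \ref{betti} gives $\int_S\omega_n^d>0$.

For a rational matrix $b$, the bundle $\overline M(b)=\sum b_{ij}\overline M_{ij}$ is a limit of $\QQ$-line bundles $M^\varepsilon(b)$ on smooth compactifications of $S$, which we choose linear in $b$. For bounded $b$, the errors in the divisors and in their Green functions lie between $\pm\varepsilon D$, for a fixed boundary divisor $D$. The geometric volume of $\overline M(b)$ is $\vol(b)=\lim\vol M^\varepsilon(b)$ \cite[\S5.2]{YZ}. The usual Lipschitz estimate for volumes comes from restricting to a general member of a fixed base point free linear system, so it is uniform in the compactification. Hence the same limit defines a continuous function of real matrices $b$.

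Take $b=(n_in_j)$. The metric of $\overline M(b)$, viewed on $M^\varepsilon(b)+\varepsilon D$, has plurisubharmonic local weights which are bounded above near the boundary. It therefore extends to a singular metric with semipositive curvature. By Boucksom's theorem \cite{Bo}, the volume of a class is at least the integral of the top power of the absolutely continuous part of any closed positive current in it. So $\vol(b)\ge\int_S\omega_n^d>0$.

A neighborhood of $b$ is then contained in the convex hull of finitely many rational matrices of positive volume. For each of these, the height inequality of \cite[\S5.3]{YZ} bounds the associated height below by $c_1h-c_2$ on a dense open set. By linearity the bound holds throughout the neighborhood. We conclude by compactness of the unit sphere.
\end{proof}

By Lemmas \ref{zero} and \ref{ineq}, the points of a dense open set at which the $Z_{i,s}$ are dependent have height at most $c_2/c_1$. Corollary \ref{C3} shows that they are not Zariski dense, which proves Theorem \ref{T5}.

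\end{document}
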